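# Link invariants determine a modular category, but no finite set of links does

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonderson, Delaney, Galindo, Rowell, Tran and Wang proposed that some finite set of links gives a complete invariant of modular categories. We disprove this, already for ordinary Drinfeld doubles of finite $p$-groups. The proof uses the Goff–Mason–Ng equivalence, which trades a group extension for a 3-cocycle. We then show that the set of all links is a complete invariant, and that closed 3-manifolds determine a modular category up to an explicit sign twist. Finally, we show that a unitary modular category is determined by its projective mapping class group representations, as Wen proposed, although no bounded range of genera suffices.

## 1. Introduction

### Previous results

Mignard and Schauenburg [MS] showed that the modular data $(S,T)$ do not determine a modular category. Their smallest examples are separated by adding the Whitehead link [BD+], and all of them by adding the Borromean rings [KMS]. The authors of [BD+] speculated that some finite set of links would give a complete invariant.

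The strongest negative result I know is due to Luo and Tian [LT]. They found inequivalent twisted doubles of $(\mathbb Z/p)^3$ that agree on all links with at most **two** components. Their examples are separated using the Borromean rings.

In the positive direction, the following is known.

- The once-extended TQFT determines the category [BDSV], but that TQFT includes the category as its value on the circle.
- Hagge and Titsworth [HT] used invariant theory to obtain separating invariants, including for multiplicity-free modular categories. These are polynomials in structure constants.
- Completeness of the set of all link invariants is expected on physical grounds in [BD+], but is not proved there.
- McNamara and Wang [MW] reconstruct a unitary field theory from its closed partition functions. To my knowledge this recovers state spaces and bordism operators, and not the modular category.
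- Wen [W] proposed that mapping class group representations characterize topological order. This is known for abelian theories (see [Ga]), and genus two separates the smallest Mignard–Schauenburg examples [WW].

### New results

Categories are over $\mathbb C$. Manifolds are oriented. Links lie in $S^3$, are framed and oriented, and are colored by simple objects.

**Theorem A.** *Let $p$ be an odd prime, $n\ge4$ and $N\ge 1$. There are finite $p$-groups $G_0,\dots,G_N$ such that the modular categories $\operatorname{Rep}D(G_j)$ are pairwise inequivalent as braided tensor categories, and yet:*

1. *their simple objects have a common labeling under which they agree on every link colored with fewer than $n$ distinct labels, and in particular on every link with fewer than $n$ components;*
2. *their mapping class group representations for the closed surface of genus $g$ are isomorphic whenever $2g<n$;*
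3. *they agree on every closed connected 3-manifold $M$ with $\dim H_1(M;\mathbb F_p)<n$.*

Hence no finite collection of links, closed surfaces and closed 3-manifolds gives a complete invariant. The next three theorems describe what the infinite collections determine.

**Theorem B.** *A bijection between the simple objects of two modular categories that preserves all colored link invariants is induced by a ribbon equivalence.*

There are only finitely many modular categories of each rank [BNRW], and finitely many bijections between their labels. So Theorem B implies that for each *fixed rank* a finite set of links is complete. By Theorem A, this set must depend on the rank.

Let $\eta$ be a $\mathbb Z/2$-grading of a modular category $\mathcal C$, written as signs $\eta_a=\pm1$ on simple objects. Give $\mathrm{sVec}$ the trivial twist, so that the odd line has dimension $-1$. Define $\mathcal C^\eta\subset\mathcal C\boxtimes\mathrm{sVec}$ by pairing even objects with the even line and odd objects with the odd line.

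Call a spherical fusion category *positive* if all simple objects have positive dimension. Unitary categories are positive.

**Theorem C.** *Modular categories $\mathcal C,\mathcal C'$ have the same Reshetikhin–Turaev invariant on every closed 3-manifold if and only if $\mathcal C'$ is ribbon equivalent to $\mathcal C^\eta$ for some grading $\eta$. If both are positive, this means that they are ribbon equivalent.*

The twist cannot be omitted. For the semion category it changes the self-braiding from $i$ to $-i$.

The Turaev–Viro invariant of a spherical fusion category is the Reshetikhin–Turaev invariant of its center [TV], and the center determines the Morita class [ENO2]. So Theorem C shows that *unitary fusion categories with the same Turaev–Viro invariants are Morita equivalent*. Compare Kawahigashi's question in [Oh, Chapter 9].

**Theorem D.** *Let $\mathcal C,\mathcal C'$ be positive modular categories. Suppose that for all sufficiently large $g$, their projective representations of the mapping class group of the closed genus $g$ surface are isomorphic. Then $\mathcal C$ and $\mathcal C'$ are ribbon equivalent.*

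Theorem D assumes no preferred bases and no compatibility between different genera.

### Methods and credit

Goff, Mason and Ng [GMN] dualize an abelian normal subgroup to turn an extension class into a 3-cocycle. They use this to produce equivalences. We use it to prove an inequivalence: an extension class invisible to small links becomes a phase in a Dijkgraaf–Witten sum, where it forces cancellation.

Our extension comes from shifted cyclic subgroups, as in Carlson's rank varieties [Ca]. Restriction to the subgroup generated by the colors also appears in [LT].

Theorems B–D use different tools. Theorem B combines the invariant-theoretic viewpoint of [HT] with surgery. Lemma 5 is in the spirit of Lovász's homomorphism counting [Lo].

## 2. Conventions

The following facts are standard; see [BK, Tu, ENO1].

Let $I$ label the simple objects of a modular category $\mathcal C$, with unit $1$. The dimensions $d_a$ are real and nonzero, and the twists $\theta_a$ are roots of unity. If $\mathcal C$ is positive, then $d_a\ge1$, with equality exactly for invertible $a$. Put
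$$\mathcal D=\Big(\sum_a d_a^2\Big)^{1/2}>0,\qquad \kappa=\mathcal D^{-1}\sum_a d_a^2\theta_a .$$

Write $\langle L;a\rangle$ for the invariant of an $l$-component link $L$ colored by $a\in I^l$. It is multiplicative under split union, and components colored $1$ may be erased.

The matrix $s=(s_{ab})$ of the 0-framed Hopf link satisfies $s_{1b}=d_b$ and $(s^2)_{ab}=\mathcal D^2\delta_{a,b^*}$. The Verlinde formula is
$$\dim\operatorname{Hom}(1,a\otimes b\otimes c)=\mathcal D^{-2}\sum_e s_{ae}s_{be}s_{ce}/d_e. \tag{1}$$

If $M$ is surgery on $L$, and the linking matrix of $L$ has signature $\sigma$, then
$$\tau_{\mathcal C}(M)=\kappa^{-\sigma}\mathcal D^{-l-1}\sum_{a\in I^l}d_{a_1}\cdots d_{a_l}\langle L;a\rangle. \tag{2}$$

A 0-framed circle colored by $\Omega=\sum_e d_e\,e$ acts on the strands it encircles as $\mathcal D^2$ times the projection onto their $1$-isotypic part. We use this in the following form. Let $c$ be simple, and let $v_i\in\operatorname{Hom}(c,Y)$ and $v^i\in\operatorname{Hom}(Y,c)$ be bases with $v^iv_j=\delta_{ij}\mathrm{id}_c$. Bend the $c$-strand to get $\hat v_i:1\to Y\otimes c^*$ and $\hat v^i:Y\otimes c^*\to1$. Then
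$$\big(\Omega\text{-circle around }Y\otimes c^*\big)=\frac{\mathcal D^2}{d_c}\sum_i\hat v_i\circ\hat v^i. \tag{3}$$

Primes denote the corresponding data of $\mathcal C'$.

## 3. Proof of Theorem A

### 3.1. Facts about doubles

Twisted doubles carry their canonical ribbon structure, which every braided equivalence preserves [GMN, §6]. Up to the convention $\omega\leftrightarrow\omega^{-1}$, the invariant of a closed connected 3-manifold is [DW, FQ, TV]
$$\tau_{\operatorname{Rep}D^\omega(G)}(M)=\frac1{|G|}\sum_{\varphi:\pi_1M\to G}\langle\varphi^*\omega,[M]\rangle. \tag{4}$$
For $\omega=1$ we write $\tau_G(M)$. It is a positive rational number.

The simple objects of $\operatorname{Rep}D(G)$ are pairs $a=(g,\chi)$, where $g$ represents a conjugacy class and $\chi\in\operatorname{Irr}C_G(g)$. The character $X_a$ is the conjugation-invariant function on commuting pairs with $X_a(g,y)=\chi(y)$, and with $X_a(x,y)=0$ if $x$ is not conjugate to $g$.

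If $m_i,\ell_i$ are the meridians and framing longitudes of $L$, then
$$\langle L;a\rangle=\sum_{\varphi:\pi_1(S^3\setminus L)\to G}\ \prod_iX_{a_i}\big(\varphi(m_i),\varphi(\ell_i)\big). \tag{5}$$
The mapping class group representation of a closed surface $\Sigma$ is the permutation representation on $\operatorname{Hom}(\pi_1\Sigma,G)/G$. See [DW, FQ] for both facts.

We use the following case of [GMN, Theorem 2.1].

**Duality.** *Let $G_\varepsilon$ be the extension of a finite group $H$ by a finite $H$-module $A$ with normalized 2-cocycle $\varepsilon$. Let $\hat A=\operatorname{Hom}(A,\mathbb C^*)$ and $G^\vee=\hat A\rtimes H$. Then*
$$\omega_\varepsilon\big((h_1,\lambda_1),(h_2,\lambda_2),(h_3,\lambda_3)\big)=\lambda_1\big(\varepsilon(h_2,h_3)\big)$$
*is a 3-cocycle on $G^\vee$, and $\operatorname{Rep}D(G_\varepsilon)\simeq\operatorname{Rep}D^{\omega_\varepsilon}(G^\vee)$ as braided tensor categories.*

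### 3.2. The groups

Let $H=(\mathbb Z/p)^n$, with basis $h_1,\dots,h_n$. Let $k=\mathbb F_{p^n}$, with $\mathbb F_p$-basis $\alpha_1,\dots,\alpha_n$. Define
$$u=\sum_i\alpha_i(h_i-1)\in kH,\qquad A=kH/(u).$$

**Lemma 1.** *We have $H^2(H,A)\neq0$, while $H^1(K,A)=H^2(K,A)=0$ for every proper subgroup $K<H$.*

*Proof.* Let $K$ be the kernel of a nonzero functional $c:H\to\mathbb F_p$, and let $\mathfrak m$ be the augmentation ideal of $kH$. Identify $\mathfrak m/\mathfrak m^2$ with $k\otimes_{\mathbb F_p}H$. The $k$-linear extension of $c$ sends $u$ to $\sum_i c(h_i)\alpha_i\ne0$. Hence $K$ and $u$ generate the algebra $kH$.

Since $u^p=0$, comparing dimensions gives an isomorphism of augmented algebras
$$kK\otimes_k k[z]/(z^p)\cong kH,\qquad z\mapsto u .$$
Under it, $A=kK\otimes_k k$. So $A$ is free over $kK$, and hence over the group algebra of each subgroup of $K$. This proves the vanishing.

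The Künneth formula gives
$$H^2(H,A)=\operatorname{Hom}_{kK}(k,kK)\otimes_k\operatorname{Ext}^2_{k[z]/(z^p)}(k,k)\cong k.\qquad\square$$

Fix a cocycle $\varepsilon$ whose class is nonzero. Put $G=A\rtimes H$ and $G'=G_\varepsilon$.

### 3.3. The doubles are inequivalent

**Lemma 2.** *There is a closed connected 3-manifold $M$ with $0<\tau_{G'}(M)<\tau_G(M)$.*

*Proof.* We first show that $[\omega_\varepsilon]\neq0$ in $H^3(G^\vee,\mathbb C^*)$. Use the Hochschild–Serre spectral sequence of $\hat A\to G^\vee\to H$.

The cocycle $\omega_\varepsilon$ depends on its last two arguments only through $H$, so it has filtration degree at least 2. Restricting its first argument to $\hat A$ shows that it represents $\pm[\varepsilon]$ in
$$E_2^{2,1}=H^2\big(H,\operatorname{Hom}(\hat A,\mathbb C^*)\big)=H^2(H,A).$$

The only differential entering this position is $d_2$, from $E_2^{0,2}=H^2(\hat A,\mathbb C^*)^H$. Consider the automorphism $(h,\lambda)\mapsto(h,\lambda^{-1})$ of $G^\vee$. It acts by $-1$ on $E_2^{2,1}$. It acts trivially on $E_2^{0,2}$, because $H^2(\hat A,\mathbb C^*)$ is the group of alternating bicharacters. By naturality $2d_2=0$, so this $d_2$ vanishes because $p$ is odd. Thus $[\omega_\varepsilon]\ne0$.

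Now $H^3(G^\vee,\mathbb C^*)=\operatorname{Hom}(H_3(G^\vee,\mathbb Z),\mathbb C^*)$. Every class in $H_3(G^\vee,\mathbb Z)$ is represented by a closed oriented 3-manifold, which we may take connected by forming connected sums. So there are $M$ and $\varphi:\pi_1M\to G^\vee$ with $\langle\varphi^*\omega_\varepsilon,[M]\rangle\ne1$.

Apply the duality to $\varepsilon$ and to the zero cocycle. By (4),
$$\tau_{G'}(M)=\frac1{|G^\vee|}\sum_{\varphi}\langle\varphi^*\omega_\varepsilon,[M]\rangle,\qquad \tau_G(M)=\frac1{|G^\vee|}\sum_\varphi1,$$
where both sums run over $\operatorname{Hom}(\pi_1M,G^\vee)$. The terms of the first sum are roots of unity, and not all equal 1. Taking real parts gives the strict inequality. $\square$

### 3.4. The groups are locally isomorphic

For $K\le H$ and a subgroup $Z$ of $G$ or $G'$, let $Z_K$ be the group of elements of $Z$ lying over $K$. For proper $K$, a *chart over $K$* is an isomorphism $f:G_K\to G'_K$ inducing the identity on $A$ and on $K$. Charts have three properties.

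- **(i)** Charts over $K$ exist, and any two differ by conjugation by an element of $A$. This follows from $H^2(K,A)=H^1(K,A)=0$.
- **(ii)** A chart restricts to a chart over any subgroup of $K$.
- **(iii)** If $z\in G$ and $z'\in G'$ have the same image in $H$, then $y\mapsto z'f(z^{-1}yz)z'^{-1}$ is again a chart over $K$. This holds because $H$ is abelian and $z,z'$ act identically on $A$.

Call a homomorphism from a group $\Gamma$ to $G$ or $G'$ *small* if its image in $H$ is proper.

By (i) and (ii), composing with charts gives a well-defined bijection between $A$-conjugacy classes of small homomorphisms to $G$ and to $G'$. It preserves the sizes of these classes, and it is $H$-equivariant by (iii). So it induces a bijection
$$\beta:\{\text{small }\Gamma\to G\}/G\longrightarrow\{\text{small }\Gamma\to G'\}/G'$$
that preserves orbit sizes and is natural in $\Gamma$.

If $\dim H_1(\Gamma;\mathbb F_p)<n$, then every homomorphism is small. Taking $\Gamma$ to be a surface group or a 3-manifold group proves parts 2 and 3 of Theorem A for the pair $G,G'$.

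### 3.5. Matching the simple objects

**Lemma 3.** *There is a bijection $a\mapsto a'$ between the simple objects of $\operatorname{Rep}D(G)$ and $\operatorname{Rep}D(G')$ such that*
$$X_{a'}(f(x),f(y))=X_a(x,y)$$
*for every chart $f$ and all commuting $x,y$ in its domain.*

*Proof.* For $\Gamma=\mathbb Z$, the map $\beta$ matches the conjugacy classes of $G$ and $G'$. Fix a class representative $g\in G$, lying over $h\in H$, and let $g'$ be its image under some chart. Put
$$Z=C_G(g),\qquad Z'=C_{G'}(g'),\qquad B=A^h=A\cap Z=A\cap Z'.$$

Call a chart *based* if it sends $g$ to $g'$. By (i) and (ii), based charts exist over every proper $K$ containing $h$, and any two over $K$ differ by conjugation by an element of $B$. A based chart maps $Z_K$ isomorphically onto $Z'_K$.

Every element of $Z$ or $Z'$ lies over such a $K$. Hence $Z$ and $Z'$ have the same image $S\le H$. Moreover, for $y\in Z$, the $B$-conjugacy class of $f(y)$ does not depend on the based chart $f$ defined at $y$.

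We claim that for each $\chi\in\operatorname{Irr}Z$ there is $\chi'\in\operatorname{Irr}Z'$ with
$$\chi'(f(y))=\chi(y)\quad\text{for all based charts } f \text{ and all } y\in Z\text{ in their domains}. \tag{6}$$
Choose a linear constituent $\lambda$ of $\chi|_B$, and let $T\le S$ be its stabilizer. Then $h\in T$, and $Z_T$ and $Z'_T$ are the inertia groups of $\lambda$ in $Z$ and $Z'$.

*Case 1: $T\ne H$.* By Clifford theory, $\chi=\operatorname{Ind}_{Z_T}^Z\psi$ for an irreducible $\psi$ lying over $\lambda$. Take a based chart $f$ over $T$ and set
$$\chi'=\operatorname{Ind}_{Z'_T}^{Z'}(\psi\circ f^{-1}).$$
This is irreducible, again by Clifford theory.

The subgroups $Z_T$ and $Z'_T$ are normal with quotient $S/T$, so $\chi$ and $\chi'$ vanish outside them. Let $y\in Z_T$, and let $z\in Z$ and $z'\in Z'$ have the same image in $S$. The chart in (iii) is then based. Hence $f(zyz^{-1})$ and $z'f(y)z'^{-1}$ are $B$-conjugate. Summing the values of $\psi\circ f^{-1}$ over $S/T$ gives (6).

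*Case 2: $T=H$.* Now $B_0=\ker\lambda$ is normal in $Z$ and $Z'$, and $\chi$ factors through $Z/B_0$. The group $B/B_0$ is central in $Z'/B_0$. Therefore $y\mapsto f(y)B_0$ does not depend on the based chart, and it defines a map $Z\to Z'/B_0$.

Any two elements of $Z$, together with $g$, lie over a subgroup of rank at most $3<n$. So they lie in the domain of a single based chart, and the map is a homomorphism. It is onto, with kernel $B_0$. Transporting $\chi$ along $Z/B_0\cong Z'/B_0$ gives (6).

This proves the claim. Equation (6) determines $\chi'$, and the construction is symmetric in $G$ and $G'$. So $\chi\mapsto\chi'$ is a bijection. Set $(g,\chi)'=(g',\chi')$.

It remains to check the character identity. If $x$ is not conjugate to $g$, then $f(x)$ is not conjugate to $g'$, and both sides vanish. Otherwise, since $\beta$ is well defined for $\Gamma=\mathbb Z^2$, we may assume that $x=g$ and that $f$ is based. The identity is then (6). $\square$

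### 3.6. End of the proof

Suppose $L$ is colored with fewer than $n$ distinct labels $(g,\chi)$. The images in $H$ of these elements $g$ generate a proper subgroup $K$.

Meridians generate $H_1(S^3\setminus L)$. So every $\varphi$ that contributes to (5) has image in $G_K$, and likewise for $G'$. Composing with a single chart over $K$ matches the two sums term by term, by Lemma 3. This proves part 1 for the pair $G,G'$.

Now put $G_j=(G')^j\times G^{N-j}$ for $0\le j\le N$. The category of a direct product is the Deligne product of the categories of its factors, so parts 1–3 hold factor by factor. For $M$ as in Lemma 2, the numbers
$$\tau_{G_j}(M)=\tau_{G'}(M)^j\,\tau_G(M)^{N-j}$$
are distinct. Hence the categories are pairwise inequivalent. $\square$

## 4. Proof of Theorem B

Identify the two label sets by the given bijection. Then $d_a$, $\theta_a$, $s$ and $\mathcal D$ agree. The units agree, because the row $(d_b)_b$ occurs only once in the invertible matrix $s$. Duals agree by the formula for $s^2$, and the fusion coefficients $N_{ab}^c$ agree by (1).

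**The parameter space.** In both categories, identify $\operatorname{Hom}(c,a\otimes b)$ with $V_{ab}^c=\mathbb C^{N_{ab}^c}$. The associator and braiding have components
$$F^{abc}_{z;e,f}:V_{ab}^e\otimes V_{ec}^z\to V_{bc}^f\otimes V_{af}^z,\qquad R^{ab}_c:V_{ab}^c\to V_{ba}^c.$$
Their inverses have components $\bar F,\bar R$ going in the opposite directions.

Let $W$ be the vector space of all tuples $(F,\bar F,R,\bar R)$ of such linear maps. The reductive group $\mathcal G=\prod GL(V_{ab}^c)$ acts on $W$. The inverse relations and the pentagon and hexagon equations define a closed $\mathcal G$-stable subset $X\subset W$.

Each $y\in X$ defines a semisimple braided monoidal category $\mathcal C_y$. No separate unit data are needed, since $1\otimes1\cong1$ and tensoring with $1$ is an equivalence [EGNO, §§2.1–2.2].

An element of $\mathcal G$ carrying $y$ to $y'$ is the same thing as a braided tensor structure on the identity functor $\mathcal C_y\to\mathcal C_{y'}$. Our categories give points $x,x'\in X$, and we will show that they lie in one orbit.

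**Lemma 4.** *The orbits of $x$ and $x'$ are closed.*

*Proof.* Let $y$ lie in the closure of $\mathcal Gx$. We first check that $\mathcal C_y$ is rigid.

The component $F^{aa^*a}_{a;1,1}$ and the corresponding component of $\bar F$ are maps in opposite directions between two lines. Their composite is a $\mathcal G$-invariant polynomial. It is nonzero at $x$ by rigidity, so it is nonzero at $y$.

This holds for every $a$. So for nonzero maps $1\to a\otimes a^*$ and $a^*\otimes a\to1$ in $\mathcal C_y$, both zigzag composites are nonzero scalars. Normalize the first to be the identity. The second is then idempotent, so it is also the identity. Hence $\mathcal C_y$ is a fusion category.

Let $T_0\subset\mathcal G$ be the torus of elements acting on $V_{ab}^c$ by $\lambda_a\lambda_b/\lambda_c$, for $\lambda\in(\mathbb C^*)^I$. It acts trivially on $W$. An element of $\operatorname{Stab}(y)$ defines a tensor autoequivalence of $\mathcal C_y$, which is isomorphic to the identity exactly when the element lies in $T_0$.

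By Ocneanu rigidity, a fusion category has only finitely many tensor autoequivalences up to isomorphism [ENO1, Theorem 2.31]. So $\operatorname{Stab}(y)/T_0$ is finite.

Thus every orbit in the closure of $\mathcal Gx$ has dimension $\dim\mathcal G-\dim T_0$. The boundary of an orbit consists of orbits of smaller dimension, so here it is empty. The same argument applies to $x'$. $\square$

Invariant polynomials separate the closed orbits of a reductive group. By the first fundamental theorem for general linear groups, $\mathbb C[W]^{\mathcal G}$ is spanned by *complete contractions*. (See [PV] for both facts.) A complete contraction takes a tensor product of components of $F,\bar F,R,\bar R$ and pairs each factor $V_{ab}^c$ with a factor $(V_{ab}^c)^*$. It suffices to show that every complete contraction has the same value at $x$ and $x'$.

**Contractions are link invariants.** Identify $(V_{ab}^c)^*$ with $\operatorname{Hom}(a\otimes b,c)$ by composition.

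A matrix entry of $F,\bar F,R$ or $\bar R$ is a scalar endomorphism of a simple object $z$, composed of trivalent vertices and possibly one crossing. Taking the trace writes it as $d_z^{-1}$ times the value of a closed ribbon graph.

Up to such factors, a complete contraction is therefore the value of a split union of closed ribbon graphs whose coupons are matched in pairs. Each pair is labeled $v_i:c\to a\otimes b$ and $v^i:a\otimes b\to c$, and is summed over dual bases.

Bend the $c$-legs to obtain coupons $\hat v_i$ and $\hat v^i$. By an ambient isotopy of $S^3$, which drags the strands along, bring the two coupons of each pair into a small ball of their own, in the position $\hat v_i\circ\hat v^i$. By (3), the sum over $i$ equals $d_c/\mathcal D^2$ times three parallel strands encircled by $\Omega$.

Make this replacement for every pair. No coupons remain, so the contraction is a linear combination of colored link invariants. The colored links can be chosen to depend only on the pattern of the contraction, and the coefficients depend only on the dimensions. By hypothesis, the values at $x$ and $x'$ agree.

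So $x'\in\mathcal Gx$, which gives a braided equivalence inducing the prescribed bijection. It preserves the twists, so it is a ribbon equivalence. $\square$

## 5. Proof of Theorem C

The next lemma recovers a matching of labels from sums over labels. Write $[m]=\{1,\dots,m\}$, and regard $a\in I^m$ as a map $[m]\to I$.

**Lemma 5.** *Let $I,I'$ be nonempty finite sets with positive weight functions $w,w'$. Let $\Phi_t:I^{l_t}\to\mathbb C$ and $\Phi'_t:(I')^{l_t}\to\mathbb C$ be families with a common index set. Suppose that*
$$\sum_{a\in I^m}\prod_{i=1}^mw(a_i)\prod_{j=1}^r\Phi_{t_j}(a\circ f_j) \tag{7}$$
*equals its primed version for all $m\geq1$, all $r\ge0$, all indices $t_j$ and all maps $f_j:[l_{t_j}]\to[m]$. Then there is a map $\pi:I\to I'$ with $\Phi'_t(\pi\circ a)=\Phi_t(a)$ for all $t$ and $a$.*

*Proof.* Take $m=|I|$. Each product $\prod_j\Phi_{t_j}(a\circ f_j)$, together with its primed version, defines a function on the finite set $I^m\sqcup(I')^m$. These functions span a unital algebra. By interpolation, this algebra contains the indicator function of each class of points that it does not separate.

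Let $b\in I^m$ list all the elements of $I$. Apply the hypothesis, extended linearly, to the indicator of the class of $b$. The unprimed sum is positive, so this class contains some $b'\in(I')^m$.

Set $\pi(b_i)=b'_i$. Every tuple in $I$ has the form $b\circ f$, so $\pi$ has the required property. $\square$

*Proof of Theorem C.* In $\mathrm{sVec}$ with trivial twist, a link evaluates to the product of the dimensions of its colors. Hence
$$\langle L;a\rangle_{\mathcal C^\eta}=\eta_{a_1}\cdots\eta_{a_l}\langle L;a\rangle_{\mathcal C}. \tag{8}$$
So $\mathcal C^\eta$ is modular, with dimensions $\eta_ad_a$ and twists $\theta_a$. The signs cancel in (2), which proves the "if" direction.

Conversely, suppose $\tau_{\mathcal C}=\tau_{\mathcal C'}$. The value on $S^3$ gives $\mathcal D=\mathcal D'$. Choose $q>0$ such that all twists in both categories are $q$-th roots of unity. Then $q$-surgery on the unknot has invariant $\kappa^{-1}$, so $\kappa=\kappa'$. Therefore the sum in (2) is the same in both categories, for every link.

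We apply Lemma 5 with
$$w(a)=d_a^2,\qquad \Phi_L(a)=\frac{\langle L;a\rangle}{d_{a_1}\cdots d_{a_l}}.$$
By taking split unions, it suffices to check (7) for one link $L$ and one map $f:[l]\to[m]$. By adding split 0-framed unknots, we may assume that $f$ is onto.

Join the components in each fiber of $f$ into a single component by band sums that respect orientations and framings. This uses $l-m$ disjoint bands. Encircle each band with a 0-framed unknot, and call the resulting link $L^\sharp$.

By (3) with $Y=c=a$, an $\Omega$-circle around a band colored $a$ cuts that band and contributes $\mathcal D^2/d_a$. So the sum in (2) for $L^\sharp$ is
$$\mathcal D^{2(l-m)}\sum_{a\in I^m}\prod_id_{a_i}^{\,2-|f^{-1}(i)|}\,\langle L;a\circ f\rangle=\mathcal D^{2(l-m)}\sum_{a\in I^m}\prod_id_{a_i}^2\;\Phi_L(a\circ f).$$
This verifies the hypothesis of Lemma 5. We obtain $\pi:I\to I'$ preserving every $\Phi_L$.

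In particular, $\pi$ preserves the entries of the invertible matrix $\tilde s_{ab}=s_{ab}/(d_ad_b)$, so it is injective. By symmetry $|I|=|I'|$, so $\pi$ is bijective. Use it to identify $I$ with $I'$.

The unit labels the unique row of ones in $\tilde s$, so the units agree. The equations $\sum_b\tilde s_{ab}d_b^2=\mathcal D^2\delta_{a,1}$ determine the numbers $d_b^2$. Hence $d'_a=\eta_ad_a$ for some signs $\eta_a$, and
$$\langle L;a\rangle'=\eta_{a_1}\cdots\eta_{a_l}\langle L;a\rangle .$$

By (1), the dimensions of $\operatorname{Hom}(1,a\otimes b\otimes c)$ in the two categories differ by the factor $\eta_a\eta_b\eta_c$. Both are nonnegative, so this factor is $1$ whenever they are nonzero. Thus $\eta$ is a grading.

By (8) and Theorem B, $\mathcal C'\simeq\mathcal C^\eta$. If both categories are positive, then $\eta$ is trivial. $\square$

## 6. Proof of Theorem D

We use three standard properties of the Reshetikhin–Turaev theory [Tu, Chapters III–V; BK, Chapters 4–5]. Write $V(P;c)$ for the space of a surface $P$ with boundary labels $c$.

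**(M1) Factorization.** Cutting a surface along disjoint curves decomposes its space as a direct sum, over labelings of the curves, of tensor products of the spaces of the pieces. The two sides of each curve carry dual labels.

The Dehn twist about a curve $\gamma$ has a canonical lift $t_\gamma$, which acts by $\theta_c$ on the summand where $\gamma$ has label $c$. If $\gamma$ lies in one piece, then $t_\gamma$ acts on that tensor factor. The operator of a mapping class $f$ conjugates $t_\gamma$ to $t_{f(\gamma)}$. There is no anomaly in genus zero, so the operators $t_\gamma$ satisfy the lantern relation exactly.

**(M2) Verlinde formula.** Put $\xi(a)=\mathcal D^2/d_a^2$. For a connected surface $Q$ of genus $h$,
$$\dim V(Q;c)=\sum_{a\in I}\xi(a)^{h-1}\prod_i\frac{s_{ac_i}}{d_a}.$$

**(M3) Open books.** Let $J\subset S^3$ be a fibered link with $l$ components, framed by its fiber $P$. Write its monodromy as a word in Dehn twists, and let $t_J$ be the corresponding product of operators $t_\gamma^{\pm1}$. Then
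$$\Phi_J(a):=\sum_{c\in I^l}\operatorname{tr}\big(t_J\mid V(P;c)\big)\prod_i\frac{s_{a_ic_i^*}}{d_{a_i}}=\kappa^{e}\,\mathcal D^{l-1}\,\frac{\langle J;a\rangle}{d_{a_1}\cdots d_{a_l}}. \tag{9}$$
The integer $e$ depends only on $P$ and the word, and not on the category.

Formula (9) is the gluing axiom. The traces are the coordinates of the vector of the mapping torus of $P$. Filling in a binding component colored $a_i$ pairs this vector with a row of $s/\mathcal D$. The result is the invariant $\mathcal D^{-1}\langle J;a\rangle$ of $(S^3,J)$, up to a power of $\kappa$ given by signatures and Maslov indices. Other orientation conventions replace $J$ by its reverse or its mirror image, which does not affect the argument.

Choose $g_0\ge3$ such that the projective representations are isomorphic for all $g\ge g_0$.

**Step 1: removing the projective ambiguity.** Let $U$ be a projective intertwiner in genus $g\ge g_0$. Then $Ut_\gamma U^{-1}=\lambda_\gamma t'_\gamma$ for some scalars $\lambda_\gamma$. By (M1), $\lambda_\gamma$ takes a single value $\lambda$ on nonseparating curves.

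In genus at least 3 there is a lantern whose seven curves are all nonseparating [FM, §5.1]. Hence $\lambda^4=\lambda^3$, so $\lambda=1$.

A separating curve $\gamma$ has a side of genus at least 2. That side is a four-holed sphere glued along three circles to a connected surface. This gives a lantern containing $\gamma$ whose other six curves are nonseparating. So $\lambda_\gamma=1$ as well.

Consequently, every word in the operators $t_\gamma^{\pm1}$ has the same trace in the two theories.

**Step 2: matching labels.** Take fibered links $J_1,\dots,J_r$ with fibers $P_j$, maps $f_j:[l_j]\to[m]$, and integers $h_1,\dots,h_m\ge g_0$.

Let $Q_i$ be a connected surface of genus $h_i$ with one boundary circle for each pair $(j,\nu)$ such that $f_j(\nu)=i$. Glue that circle to the $\nu$-th boundary circle of $P_j$. The result is a closed surface. Each of its components contains some $Q_i$, and so has genus at least $g_0$.

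By (M1) and (M2), the trace of $\prod_jt_{J_j}$ on the space of this surface is
$$\sum_{a\in I^m}\prod_i\xi(a_i)^{h_i-1}\prod_j\Phi_{J_j}(a\circ f_j).$$
By Step 1, applied to each component, this equals its primed version.

Apply Lemma 5 with weight $w=\xi^{g_0-1}$, and with the family consisting of $\xi$ and all the $\Phi_J$. Extra factors of $\xi$ correspond to raising the genera $h_i$. We obtain $\pi:I\to I'$ preserving $\xi$ and every $\Phi_J$.

**Step 3: normalizing the unit.** By positivity,
$$\mathcal D^2=\xi(1)=\xi'(\pi(1))\le\mathcal D'^2 .$$
By symmetry $\mathcal D=\mathcal D'$. So $\pi$ preserves dimensions, and $v=\pi(1)$ is invertible. Formula (9) now gives
$$\kappa^e\langle J;a\rangle=(\kappa')^e\langle J;\pi\circ a\rangle'. \tag{10}$$

We claim that tensoring all colors of $J$ with one invertible object $z$ does not change its invariant. This operation adds a parallel copy of $J$ colored $z$. The double braiding of $z$ with a simple object is a scalar. So the added copy contributes
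$$(\theta'_z)^{\sum_{i,j}\Lambda_{ij}}\prod_i\mu_i^{\sum_j\Lambda_{ij}},$$
where $\Lambda$ is the linking matrix of $J$, and $\mu_i$ is the double braiding of $z$ with the $i$-th color. Since $J$ is framed by a Seifert surface, every row of $\Lambda$ sums to zero. This proves the claim.

Taking all $a_i=1$ in (10) therefore gives $\kappa^e=(\kappa')^e$. Replace $\pi(a)$ by $\pi(a)\otimes v^{-1}$. Then $\pi(1)=1$, and
$$\langle J;a\rangle=\langle J;\pi\circ a\rangle'\quad\text{for every fibered link } J \text{ with its fiber framing}. \tag{11}$$

**Step 4: passing to all links.** A Hopf link is fibered, and its fiber framing is $\pm1$ on each component. Coloring it $(a,1)$ in (11) shows that $\pi$ preserves twists. So (11) holds for every framing of $J$.

In particular, $\pi$ preserves $s$. It is therefore injective, and bijective by symmetry. It commutes with duality, by the formula for $s^2$. So (11) also holds for every orientation of the components of $J$.

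By a theorem of Stallings [St], every link in $S^3$ is a sublink of a fibered link. Coloring the extra components by $1$ shows that $\pi$ preserves all colored link invariants. Theorem B completes the proof. $\square$
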